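\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fGV}{f_{\rm GV}(n,d)}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\title{A Superlinear Improvement of the Gilbert--Varshamov Bound\\ for Binary Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $A_2(n,d)$ for the largest size of a binary code with length $n$ and distance at least $d$, and $V(n,d)$ for the number of points in a Hamming ball of radius $d$. At fixed relative distance, Jiang and Vardy improved the Gilbert--Varshamov bound by a factor of order $n$. We raise this factor to $n^{3/2-o(1)}$: for every $\varepsilon>0$ and all sufficiently large $n$,
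\[
A_2(n,d)\ \ge\ \frac{n^{3/2}}{(\log_2 n)^{16}}\cdot\frac{2^n}{V(n,d-1)}
\]
whenever $\varepsilon\le d/n\le 1/2-\varepsilon$. The codes are unions of cosets of a random linear code that is invariant under a group of affine maps. The analysis rests on a stability theorem for the entropy bound on the number of low-weight words in a linear code.
\end{abstract}

\section{Introduction}

Let $A_2(n,d)$ be the largest cardinality of a subset of $\F_2^n$ whose elements are at mutual Hamming distance at least $d$, and put $V(n,d)=\sum_{i=0}^d\binom ni$. Logarithms are to base $2$, and $h$ is the binary entropy function. The bound of Gilbert~\cite{Gilbert} and Varshamov~\cite{Varshamov} reads
\begin{equation}\label{GV}
A_2(n,d)\ \ge\ \fGV\ :=\ \frac{2^n}{V(n,d-1)} .
\end{equation}
In 2004, Jiang and Vardy~\cite{JV} proved that
\begin{equation}\label{JV}
A_2(n,d)\ \ge\ c\,\fGV\,\log V(n,d-1)
\end{equation}
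for $d/n\le0.499$. When $d$ is proportional to $n$, this gains a factor of order $n$ over~\eqref{GV}. The same gain has since been obtained for all relative distances below $1/2$ and for larger alphabets~\cite{VuWu,KLT}, and also for linear codes~\cite{GZ,YZ2,Saglam}. To our knowledge, no larger order of growth has been established for binary codes at any fixed relative distance in $(0,1/2)$. We obtain one from the following result.

\begin{theorem}\label{cosets}
For every $\varepsilon>0$ there is an $n(\varepsilon)$ with the following property. If $n\ge n(\varepsilon)$ and $\varepsilon\le d/n\le 1/2-\varepsilon$, then some linear code $C\subseteq\F_2^n$ of dimension $\lfloor\log\fGV\rfloor$ has
\[
N=\bigl\lceil 2n^{3/2}(\log n)^{-16}\bigr\rceil
\]
distinct cosets whose union has minimum distance at least $d$.
\end{theorem}

Since $|C|\ge\fGV/2$, our main bound is an immediate consequence.

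\begin{theorem}\label{main}
If $n\ge n(\varepsilon)$ and $\varepsilon\le d/n\le 1/2-\varepsilon$, then
\begin{equation}\label{new}
A_2(n,d)\ \ge\ \frac{n^{3/2}}{(\log n)^{16}}\cdot\frac{2^n}{V(n,d-1)} .
\end{equation}
\end{theorem}

\noindent\textbf{Remark.} There is no arithmetic condition on $n$ or $d$, and the exponent $16$ has not been optimized. The theorem does not address the case $d/n\to0$. It is also consistent with the conjecture that \eqref{GV} gives the best asymptotic \emph{rate}. Its effect is to increase the known excess of $\log A_2(n,d)$ over $\log\fGV$ from $\log n+O(1)$ to $(3/2-o(1))\log n$.
\medskip

The idea is as follows. Suppose that a group $G$ of coordinate permutations preserves a linear code $C$ of size about $\fGV$. An average coset of $C$ contains about one word of weight less than $d$. In a coset preserved by $G$, such words come in orbits, so one expects only about a fraction $1/|G|$ of these cosets to contain any. If $G$ has about $m$ orbits on the coordinates, there are about $2^m$ invariant cosets to choose from, and a greedy selection should find on the order of $m|G|$ compatible ones. A free action has $m|G|=n$. We use instead an action with many short orbits, for which $|G|=n^{1-o(1)}$ and $m=n^{1/2+o(1)}$.

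Section~\ref{sec:prior} compares \eqref{new} with earlier bounds and identifies the ideas we borrow. Section~\ref{sec:graph} contains the greedy selection (Proposition~\ref{greedy}). Section~\ref{sec:stab} proves the stability theorem (Theorem~\ref{stability}). The group and the random code are constructed in Section~\ref{sec:code}. In Section~\ref{sec:count} we verify the hypotheses of the greedy selection, which finishes the proof of Theorem~\ref{cosets}. Section~\ref{sec:open} gives an application and some questions.

\section{Comparison with Earlier Bounds}\label{sec:prior}

Fix $d/n\in(0,1/2)$. The explicit refinements of \eqref{GV} that precede~\cite{JV} gain at most a constant factor; this is checked in~\cite[Section~II]{JV}. The proof of \eqref{JV} applies a bound of Ajtai--Koml\'os--Szemer\'edi type to the graph that joins words at distance less than $d$. Vu and Wu~\cite{VuWu} extended it to $q$-ary codes, and Kim, Liu, and Tran~\cite{KLT} gave a shorter proof and a counting version. In each case the gain is proportional to the logarithm of the degree of the graph, which is $O(n)$.

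For linear codes, Gaborit and Z\'emor~\cite{GZ} gained a factor of order $n$ at rate $1/2$ and certain lengths, using double circulant codes. At general rates, a factor of order $\sqrt n$ was obtained by Hao, Huang, Livshyts, and Tikhomirov~\cite{HHLT} and by Yuan and Zhu~\cite{YZ1}. It was recently raised to order $n$ by Yuan and Zhu~\cite{YZ2} and by Saglam~\cite{Saglam}. All these bounds are $O(n\fGV)$, so \eqref{new} exceeds each of them by a factor of order at least $\sqrt n/(\log n)^{16}$. Our codes are not claimed to be linear.

The closest precedents for our method are~\cite{JV} and~\cite{GZ}. Counting orbits of low-weight words, rather than the words themselves, is the mechanism of~\cite{GZ} and of Venkatesh's lattice packings~\cite{Venkatesh}. In Euclidean space, Abuya, Gargava, and Zhao~\cite{AGZ} have combined this mechanism with a second source of gain, namely Klartag's evolving ellipsoid~\cite{Klartag}. Forming a code from cosets is a classical device; see~\cite{Ye} for a recent use of quotient Gilbert graphs. Our greedy step is a multipartite form of a standard argument for pseudorandom graphs~\cite{AKS}.

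Random codes with a prescribed group have been analyzed by Bazzi and Mitter~\cite{BM} and by Fan and Lin~\cite{FL}. They sort messages by the submodules they generate and apply an entropy bound for the number of low-weight words~\cite{Piret}. We follow this outline. However, the entropy bound is essentially attained by repetition codes (see, e.g.,~\cite{RS}), and it leaves no room to pay for short orbits. We therefore prove that it can be improved for every code that is far from a repetition code. The proof uses the Griffiths--Kelly--Sherman inequality~\cite{KS}, which has been applied to other coding problems by Macris~\cite{Macris}.

\section{Independent Transversals in Pseudorandom Graphs}\label{sec:graph}

Let $T=\F_2^m$. For $f:T\to\mathbb R$, write $\widehat f(\xi)=\E_{t\in T}f(t)(-1)^{\xi\cdot t}$. Call a function $X:T\to\{0,1,2,\dots\}$ \emph{$\sigma$-thin} if $X\le\sigma+f$ pointwise for some $f$ with $\max_\xi|\widehat f(\xi)|\le2^{-m/5}$. In the application, $X$ will count orbits of low-weight words in a coset.

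\begin{proposition}\label{greedy}
Let $0<\sigma\le1/4$, and suppose that $N\le m/(40\sigma)$ and $N<\sigma^22^{m/5}$. Given $\sigma$-thin functions $X_{ii'}$ for $1\le i<i'\le N$, there are $t_1,\dots,t_N\in T$ such that $X_{ii'}(t_i+t_{i'})=0$ for all $i<i'$.
\end{proposition}

\begin{proof}
Let $X\le\sigma+f$ be $\sigma$-thin, and let $S\subseteq T$ have size at least $2^{-m/10}|T|$. By Parseval's identity,
\[
\sum_{t\in T}\Bigl(\sum_{t'\in S}f(t+t')\Bigr)^2\le2^{-2m/5}|T|^2|S| .
\]
So the inner sum exceeds $\sigma|S|$ for at most $\sigma^{-2}2^{-3m/10}|T|$ values of $t$. For every other $t$, at most $2\sigma|S|$ elements $t'\in S$ have $X(t+t')\ne0$.

Choose $t_1,t_2,\dots$ in order. For each index not yet treated, keep the set of candidates that are compatible with all earlier choices. Suppose these sets all have size at least $2^{-m/10}|T|$. Since $N\sigma^{-2}2^{-3m/10}<2^{-m/10}$, some candidate for the current index removes at most a fraction $2\sigma$ from each later set. As $(1-2\sigma)^N\ge2^{-4\sigma N}\ge2^{-m/10}$, the size condition persists to the end.
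\end{proof}

\section{When Is the Entropy Bound Nearly Tight?}\label{sec:stab}

From now on, $c>0$ denotes a constant that depends only on $\varepsilon$ and may change between statements. We assume, as we may, that $\varepsilon<1/4$. For subspaces $Y,Y'$ of a binary space, we use the metric
\[
\dist(Y,Y')=\dim Y+\dim Y'-2\dim(Y\cap Y').
\]
A \emph{repetition code} is the span of the indicator vectors of a family of disjoint nonempty sets of coordinates, called its \emph{cells}. The family may be empty, and it need not cover all coordinates.

\begin{theorem}\label{stability}
Let $Y\subseteq\F_2^\Omega$ be a linear code, where $\Omega$ is any finite set. Let $\Delta$ be the least distance from $Y$ to a repetition code, and let $\varepsilon\le\delta\le1/2-\varepsilon$. Then there is an $\alpha\in[0,\infty)^\Omega$ such that
\[
\log\sum_{v\in Y}2^{-\alpha\cdot v}+\delta\sum_{i\in\Omega}\alpha_i\ \le\ h(\delta)\dim Y-c\Delta,
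\]
where $\alpha\cdot v$ is the sum of the $\alpha_i$ over the support of $v$.
\end{theorem}

The proof reduces the theorem to a statement about growth in Cayley graphs. Let $S$ be a set of nonzero vectors in a finite binary space, with span $\langle S\rangle$, rank $\rk S$, and nullity $\nu(S)=|S|-\rk S$. For $\phi\in\langle S\rangle$, let $|\phi|_S$ be the least number of elements of $S$ that sum to $\phi$. Given $0<\theta<1$, put
\[
\Gamma(S)=\sum_{\phi\in\langle S\rangle}\theta^{|\phi|_S},\qquad
\gamma(S)=\log\Gamma(S)-\rk S\cdot\log(1+\theta).
\]
Since $S$ contains a basis of its span, $\gamma(S)\ge0$. For a subspace $E\subseteq\langle S\rangle$, let $S/E$ be the set of distinct nonzero images of elements of $S$ modulo $E$. If $S'\subseteq S$, then
\begin{equation}\label{super}
\gamma(S)\ \ge\ \gamma(S')+\gamma(S/\langle S'\rangle).
\end{equation}
To see this, write each $\phi$ as a fixed shortest representative of its coset plus an element of $\langle S'\rangle$. This gives $\Gamma(S)\ge\Gamma(S')\Gamma(S/\langle S'\rangle)$, and the ranks add. In particular, $\gamma$ is monotone under inclusion.

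\begin{lemma}\label{growth}
If $\varepsilon\le\theta\le2\varepsilon$, there is a subspace $E\subseteq\langle S\rangle$ with $\gamma(S)\ge c\,(\dim E+\nu(S/E))$.
\end{lemma}

\begin{proof}
Put $\beta=2\sqrt\theta/(1+\theta)<0.95$, and fix an integer $p$ with $0.95^p\le\varepsilon/2$. Call $S$ \emph{sparse} if $\nu(S')\le|S'|/p$ for all $S'\subseteq S$.

Suppose first that $S$ is sparse. Let $D\subseteq\F_2^S$ be the code of linear relations among its elements, so that $\dim D=\nu(S)$. By Edmonds' theorem~\cite{Edmonds}, a matroid on $S$ with rank function $\varrho$ has $p$ disjoint bases if $|S'|\ge p\,(\varrho(S)-\varrho(S\setminus S'))$ for all $S'\subseteq S$. For the columns of a generator matrix of $D$, this difference of ranks is $\nu(S')$. Hence $D$ has $p$ disjoint information sets. Keeping only the weight on these sets and applying H\"older's inequality, we get
\[
\sum_{y\in D}\beta^{\wt y}\le(1+\beta^p)^{\nu(S)} .
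\]
For a coset $O$ of $D$, let $x_O$ be a word of least weight in $O$, and put $b_O=\sum_{x\in O}\theta^{\wt(x)/2}$. Then $\Gamma(S)=\sum_O\theta^{\wt x_O}$ and $\sum_{x\in O}\theta^{\wt x}\le\theta^{\wt(x_O)/2}b_O$. Summing over $O$ and using the Cauchy--Schwarz inequality,
\[
(1+\theta)^{2|S|}\ \le\ \Gamma(S)\sum_Ob_O^2\ =\ \Gamma(S)\,(1+\theta)^{|S|}\sum_{y\in D}\beta^{\wt y}.
\]
Consequently
\begin{equation}\label{sparse}
\gamma(S)\ \ge\ \nu(S)\log\frac{1+\varepsilon}{1+\varepsilon/2},
\end{equation}
and we may take $E=0$.

If $S$ is not sparse, let $S'$ be a minimal subset that is not sparse. Then $\nu(S')>|S'|/p$. We claim that $\gamma(S')\ge c\rk S'$. If $\nu(S')\ge2$, deleting one element leaves a sparse set of nullity at least $|S'|/(2p)$, and the claim follows from \eqref{sparse} and monotonicity. If $\nu(S')=1$, then $k=|S'|<p$, so every proper subset of $S'$, being sparse, is independent. Thus $S'$ is a circuit, and $k\ge3$ because its elements are distinct and nonzero. One element is the sum of the other $k-1$, whence
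\[
\Gamma(S')\ge(1+\theta)^{k-1}+\theta-\theta^{k-1}\ge(1+\theta)^{k-1}+\varepsilon/2 .
\]
Since $k<p$, the claim follows again. Induction on the rank, applied to $S/\langle S'\rangle$ and combined with \eqref{super}, now gives the lemma with the same constant throughout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
Let $u=\dim Y$, and let $S$ be the set of distinct nonzero coordinate functionals on $Y$. It spans the dual space $Y^*$. For $E$ as in Lemma~\ref{growth}, let $Y_1\subseteq Y$ be the annihilator of $E$, which has codimension $\dim E$. Group the coordinates that do not vanish on $Y_1$ into cells, according to their restrictions to $Y_1$. The resulting repetition code contains $Y_1$ with codimension $\nu(S/E)$. Displaying the dependence on $\theta$, we conclude that
\begin{equation}\label{gamma}
\gamma_\theta(S)\ge c\Delta\qquad(\varepsilon\le\theta\le2\varepsilon).
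\end{equation}

Put $Z(\alpha)=\sum_{v\in Y}2^{-\alpha\cdot v}$ and, for $0<t<1$,
\[
F(t)=\min_{\alpha\ge0}\Bigl(\log Z(\alpha)+t\sum_i\alpha_i\Bigr).
\]
Since $Z\ge1$, the minimum is attained, say at $\alpha(t)$. Fix $t<1/2$, and let $\mu$ be the probability measure on $Y$ proportional to $2^{-\alpha(t)\cdot v}$. Write $b(\phi)=\E_\mu(-1)^{\phi(v)}$ for $\phi\in Y^*$. All partial derivatives are nonnegative at the minimum, so $\mu(v_i=1)\le t$ for every $i$. Thus $b(\phi)\ge\theta:=1-2t$ for $\phi\in S$.

The Griffiths--Kelly--Sherman inequality~\cite{KS} states that $b(\phi+\psi)\ge b(\phi)b(\psi)$ for any measure on a finite binary space that is proportional to $\exp\bigl(\sum_\phi J_\phi(-1)^{\phi(v)}\bigr)$ with all $J_\phi\ge0$. Our $\mu$ has this form. Therefore $b(\phi)\ge\theta^{|\phi|_S}$ for all $\phi$, and
\[
\frac{2^u}{Z(\alpha(t))}=2^u\mu(0)=\sum_{\phi\in Y^*}b(\phi)\ \ge\ \Gamma(S).
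\]
Equivalently,
\begin{equation}\label{Zbound}
\log Z(\alpha(t))\ \le\ -u\log(1-t)-\gamma_{1-2t}(S).
\end{equation}
The function $F$ is concave, hence absolutely continuous on $[\delta,1/2]$. Wherever it is differentiable, $F'(t)=\sum_i\alpha_i(t)$, and so $(F(t)/t)'=-t^{-2}\log Z(\alpha(t))$. Also $F(1/2)\le u$ and $(h(t)/t)'=t^{-2}\log(1-t)$. Integration of \eqref{Zbound} gives
\[
\frac{F(\delta)}\delta\ \le\ \frac{u\,h(\delta)}\delta-\int_\delta^{1/2}\frac{\gamma_{1-2t}(S)}{t^2}\,dt .
\]
The integrand is nonnegative, and by \eqref{gamma} it is at least $c\Delta$ on $[1/2-\varepsilon,\,1/2-\varepsilon/2]$.
\end{proof}

We need a version that respects symmetry. If $Y$ is a linear space of $k$-tuples $(v^1,\dots,v^k)$ of binary words and $\alpha\in[0,\infty)^k$, put
\[
f_\alpha(Y)=\log\E_{v\in Y}\,2^{-\sum_i\alpha_i\wt v^i}.
\]
The function being averaged has nonnegative Fourier coefficients. Its average over any coset of a subspace is therefore at most its average over the subspace. For $Y'\subseteq Y$, this and positivity give $f_\alpha(Y)\le f_\alpha(Y')\le f_\alpha(Y)+\dim(Y/Y')$. Passing through the intersection, we obtain for arbitrary $Y,Y'$ that
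\begin{equation}\label{lip}
|f_\alpha(Y)-f_\alpha(Y')|\le\dist(Y,Y').
\end{equation}

\begin{corollary}\label{invariant}
Let $G$ be a finite group, let $Y$ be a right submodule of $\F_2[G]^k$, and let $\varepsilon\le\delta\le1/2-\varepsilon$. There are $\alpha\in[0,\infty)^k$ and a right-invariant repetition code $P\subseteq\F_2[G]^k$ such that
\[
f_\alpha(Y)+\delta|G|\sum_{i=1}^k\alpha_i\ \le\ -(1-h(\delta))\dim Y-c\dist(Y,P).
\]
\end{corollary}

\begin{proof}
The left side in Theorem~\ref{stability} is a convex and $G$-invariant function of $\alpha$. By averaging, we may take $\alpha$ constant on each of the $k$ copies of $G$. It remains to find an invariant repetition code within distance $7\Delta$ of $Y$.

Let $P',P''$ be repetition codes with families of cells $\cP',\cP''$. Form the bipartite graph that joins intersecting cells of the two families. The space $P'\cap P''$ has one basis vector for each component in which the two families cover the same set. So a component with $p$ vertices contributes $p-2$ or $p$ to $\dist(P',P'')$, and it contributes at least $p/3$ unless it is a pair of equal cells. Hence $|\cP'\triangle\cP''|\le3\dist(P',P'')$.

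Now let $\cP$ be the family of cells of a repetition code nearest to $Y$. Since $Y$ is invariant, $|\cP g\triangle\cP g'|\le6\Delta$ for all $g,g'\in G$. For a set $O$ of coordinates, let $p_O$ be the fraction of $g\in G$ with $O\in\cP g$. The family $\cP^*=\{O:p_O>1/2\}$ is invariant. Its members are disjoint, since any two lie in a common $\cP g$. Moreover,
\[
|\cP^*\triangle\cP|=\E_g|\cP^*\triangle\cP g|=\sum_O\min(p_O,1-p_O)\le\sum_O2p_O(1-p_O)=\E_{g,g'}|\cP g\triangle\cP g'|\le6\Delta .
\]
The repetition code with cells $\cP^*$ is thus within distance $7\Delta$ of $Y$.
\end{proof}

\section{A Random Code with Affine Symmetry}\label{sec:code}

In this section and the next, $n$ is large and $\varepsilon\le d/n\le1/2-\varepsilon$. All asymptotic estimates are uniform in $d$, with constants depending only on $\varepsilon$. We apply Corollary~\ref{invariant} with $\varepsilon/2$ in place of $\varepsilon$. A word is \emph{light} if its weight is less than $d$.

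\subsection*{The group and the coordinates}

Put $\ell=\log n$. Choose the integer $b$ for which $\zeta=(\sqrt n/\ell^2)^{1/2^b}$ lies in $[\ell^3,\ell^6)$. Then $b\ge2$ and $2^b=o(\ell)$. For all large $\zeta$ the interval $[\zeta-\zeta^{0.525},\zeta]$ contains a prime~\cite{BHP}; let $s$ be such a prime. Define
\[
Q=s^{2^b},\qquad r=\prod_{i=1}^{b-1}\frac{s^{2^i}+1}2=\frac{Q-1}{2^{b-1}(s^2-1)} .
\]
Each factor of $r$ is odd and coprime to $s-1$. Since $2^b\zeta^{-0.475}=o(1)$, we have
\begin{equation}\label{Qr}
Q\sim\sqrt n/\ell^2,\qquad s^2\le Q/r=o(\ell^{13}).
\end{equation}
The following property of $r$ is what allows us to treat every $n$ and $d$.

\begin{lemma}\label{divisors}
Every integer $z\ge0$ is a sum of at most $z/r+\ell^2Q/r$ divisors of $r$.
\end{lemma}

\begin{proof}
For $0\le w<2^{b-1}$, let $r_w$ be the product of the factors $(s^{2^i}+1)/2$ for which $2^i$ occurs in the binary expansion of $2w$. These divisors run from $r_0=1$ to $r$, and $2^{-b}s^{2w}\le r_w\le s^{2w}$. Hence $r_{w+1}/r_w\le2^bs^2$. Subtracting them greedily from $z$, in decreasing order of $w$, takes at most $z/r+2^{2b}s^2$ steps.
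\end{proof}

Let $M$ be the subgroup of order $r$ in $\F_Q^*$. Let $G$ be the group of maps $x\mapsto\lambda x+x_0$ of $\F_Q$, with $\lambda\in M$ and $x_0\in\F_Q$. Let $U$ be its normal subgroup of translations, so that $G/U\cong M$. The order $|G|=Qr$ is odd and less than $n$. Every subgroup is generated by at most $\ell$ elements, so $G$ has at most $2^{\ell^2}$ subgroups.

Write $\lfloor n/Q\rfloor=jr+m$, where $j=\bigl\lfloor(1-1/\ell)\lfloor n/Q\rfloor/r\bigr\rfloor$. By \eqref{Qr},
\begin{equation}\label{sizes}
m\sim\ell^3Q,\qquad jr\sim\ell m,\qquad \ell^2=o(m/r),\qquad \frac{m|G|}{n^{3/2}\ell^{-16}}\to\infty .
\end{equation}
Let $\Omega_0$ consist of $j$ \emph{long blocks}, each a copy of $G$ with the action by left multiplication, and $m$ \emph{short blocks}, each a copy of $\F_Q$ with the affine action. Put
\[
n_0=|\Omega_0|=Q(jr+m),\qquad n_1=n-n_0<Q,\qquad \delta=d/n_0,\qquad R=1-h(\delta).
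\]
Then $\varepsilon\le\delta\le1/2-\varepsilon/2$. We recall the standard estimate~\cite[Chapter~10]{MS}
\begin{equation}\label{volume}
2^{nh((d-1)/n)}/\sqrt{2n}\ \le\ V(n,d-1)\ \le\ 2^{nh((d-1)/n)} .
\end{equation}
It shows that $k_0:=\lfloor\log\fGV\rfloor=Rn_0+O(Q)$. Let $\kappa$ be the largest integer with $\kappa(Q-1)\le\min(Rn_0,\,k_0-n_1)$, and put $n_2=k_0-n_1-\kappa(Q-1)$. Then
\begin{equation}\label{kappa}
\kappa(Q-1)\le Rn_0,\qquad \kappa/m\to\infty,\qquad 0\le n_2=O(Q).
\end{equation}

Each divisor of $r$ is the size of a transitive $M$-set. By Lemma~\ref{divisors}, there are $M$-sets $\Omega_1,\Omega_2$ of sizes $n_1,n_2$ with $O(\ell^2Q/r)$ orbits. Let $\Omega_3$ consist of $\lceil2\ell\rceil$ fixed points. Together these three sets have $u_0=o(m/r)$ orbits, and $G$ acts on them through $M$. The $n$ coordinates of our code are $\Omega=\Omega_0\sqcup\Omega_1$. The sets $\Omega_2$ and $\Omega_3$ serve only in the next lemma.

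\begin{lemma}\label{padding}
There are $G$-invariant subspaces $C_1,\cL\subseteq\F_2^\Omega$, both vanishing on the short blocks, with the following properties.
\begin{itemize}
\item[(a)] $C_1\cong\F_2^{\Omega_1\sqcup\Omega_2}$ as a $G$-module, and restriction maps $C_1$ onto $\F_2^{\Omega_1}$.
\item[(b)] $\dim\cL=\lceil2\ell\rceil$, and every word of $\cL$ is fixed by $G$ and vanishes on $\Omega_1$.
\item[(c)] If $y\in C_1$ and $a\in\cL$ are not both zero, then $y+a$ has weight at least $d$ on the long blocks.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eta=1/2-\varepsilon/2$, and take a uniformly random $j\times u_0$ matrix $\Psi$ over the commutative ring $\F_2[M]$. If the entries of $z\in\F_2[M]^{u_0}$ generate an ideal $Y$ of dimension $p\ge1$, then $\Psi z$ is uniform on $Y^j$. By Corollary~\ref{invariant} and Markov's inequality, it has weight at most $\eta jr$ with probability at most $2^{-(1-h(\eta))jp}$. There are at most $2^p$ such ideals, since each is a cyclic code with a check polynomial of degree $p$. Each accounts for at most $2^{u_0p}$ vectors $z$. As $u_0=o(j)$, the union bound gives a $\Psi$ with $\wt(\Psi z)>\eta jr$ for all $z\ne0$.

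Embed the permutation module $\F_2^{\Omega_1\sqcup\Omega_2\sqcup\Omega_3}$ in $\F_2[M]^{u_0}$, one orbit at a time. Identify $\F_2[M]^j$ with the $U$-invariant words on the long blocks. This multiplies weights by $Q$, and $\eta jrQ\ge d$. Map $z$ to the word that equals $\Psi z$ on the long blocks, zero on the short blocks, and $z|_{\Omega_1}$ on $\Omega_1$. Let $C_1$ and $\cL$ be the images of $\F_2^{\Omega_1\sqcup\Omega_2}$ and $\F_2^{\Omega_3}$.
\end{proof}

Note that $|C_1|=2^{O(Q)}=2^{o(m)}$. We identify $T=\F_2^m$ with the space of words that are constant on each short block and zero elsewhere. These words are fixed by $G$.

\subsection*{The random code}

Since $|G|$ is odd, all $\F_2[G]$-modules are semisimple. The element $e=\sum_{g\in U}g$ is a central idempotent. The algebra $\cA=(1+e)\F_2[G]$ consists of the words on a long block that have even weight on every $U$-orbit. Its modules are the $G$-modules with no nonzero $U$-fixed vector. One of them is the space $\cB$ of even-weight words on a short block, of dimension $Q-1$. Let $\omega$ be the multiplicative order of $2$ modulo $s$, so that $\omega\ge\log s\to\infty$.

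\begin{lemma}\label{modules}
As left modules, $\cA\cong\cB^r$. Every nonzero left or right $\cA$-module has dimension at least $\omega r$.
\end{lemma}

\begin{proof}
Over the algebraic closure of $\F_2$, an $\cA$-module splits into eigenspaces for the nontrivial characters of $U$. The group $M$ permutes these characters freely. The module is therefore a sum of modules induced from such characters, and it is determined by the dimensions of the eigenspaces. These dimensions are all $1$ for $\cB$ and all $r$ for $\cA$. Modules that become isomorphic over an extension field are isomorphic (the Noether--Deuring theorem), so $\cA\cong\cB^r$.

For a module defined over $\F_2$, the set of characters that occur is also closed under squaring. If we identify the nontrivial characters with $\F_Q^*$, this set is a union of cosets of the subgroup generated by $M$ and $2$. That subgroup has order $\omega r$, because $\gcd(r,s-1)=1$. The map $g\mapsto g^{-1}$ transfers the conclusion to right modules.
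\end{proof}

In particular, there are at most $Q$ simple $\cA$-modules up to isomorphism, since each occurs in $\cB$. Let $W=\cA^j\oplus\cB^m$ be the space of words supported on $\Omega_0$ that have even weight on every $U$-orbit. Let $\Lambda=\cB^\kappa$; we call its elements \emph{messages}. Choose $\Phi\in\Hom_G(\Lambda,W)$ uniformly at random, and set
\[
C=\Phi(\Lambda)+C_1 .
\]
By construction, $\dim\Lambda+\dim C_1=k_0$. The cosets in Theorem~\ref{cosets} will have the form $a+t+C$ with $a\in\cL$ and $t\in T$.

\subsection*{Types of messages}

Let $1\le k\le4$. The \emph{type} of $x=(x^1,\dots,x^k)\in\Lambda^k$ is its left module of relations,
\[
I=\Bigl\{(\lambda_1,\dots,\lambda_k)\in\cA^k:\ \sum_i\lambda_ix^i=0\Bigr\}.
\]
For a left $\cA$-module $\cN$, let $\cN(I)\cong\Hom_G(\cA^k/I,\cN)$ be the space of tuples in $\cN^k$ that satisfy all the relations in $I$. By semisimplicity, a homomorphism defined on a submodule of $\Lambda$ extends to $\Lambda$. So if $x$ has type $I$, then $\Phi x=(\Phi x^1,\dots,\Phi x^k)$ is uniformly distributed on
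\[
W(I)=\cA(I)^j\oplus\cB(I)^m .
\]
The space $\cA(I)$ is a right submodule of $\cA^k$. It determines $I$, because $\cA^k/I$ embeds in a free module. Lemma~\ref{modules} and the identity $\cN(I)\cap\cN(I')=\cN(I+I')$ give
\begin{equation}\label{scaling}
\dim\Lambda(I)=\frac\kappa r\dim\cA(I),\qquad
\dist\bigl(\cB(I),\cB(I')\bigr)=\frac1r\dist\bigl(\cA(I),\cA(I')\bigr).
\end{equation}

\noindent\textbf{Definition.} A \emph{pattern} is a system of equations in $v^1,\dots,v^k$ of the following form. For some indices $i$, it requires $v^i=0$. The remaining indices are divided into classes. Each class has a \emph{leader} $i$ and a subgroup $K\le G$, and its equations are $gv^i=v^i$ for all $g\in K$, together with one equation $v^{i'}=g_{i'}v^i$, where $g_{i'}\in G$, for every other member $i'$. A type is \emph{regular} if it is generated by the equations of a pattern. A tuple of messages is regular if its type is.
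\medskip

There are $2^{O(\ell^2)}$ patterns. Every right-invariant repetition code in $\F_2[G]^k$ is the solution space of a pattern. Indeed, $G$ permutes the cells, and each orbit of cells covers a union of copies of $G$, which we take as a class. The cell containing the identity of the leading copy meets that copy in its own stabilizer $K$, and meets every other copy of the class in a single coset $g_{i'}K$.

Write $\cN^K$ for the space of $K$-fixed vectors of $\cN$. The number of tuples of a given regular type is at most the product of $|\Lambda^K|$ over its classes. For any such tuple, the images of the leaders under $\Phi$ are independent and uniform on the corresponding spaces $W^K$. If all the messages in the tuple are nonzero, then no $K$ contains $U$.

\section{How Many Cosets Contain a Light Word?}\label{sec:count}

We first show that irregular tuples are negligible. This is where the term $c\Delta$ of Theorem~\ref{stability} is needed.

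\begin{proposition}\label{irregular}
Let $k\le4$ and fix $w^1,\dots,w^k\in\F_2^\Omega$. The expected number of irregular $x\in\Lambda^k$ for which all the words $\Phi x^i+w^i$ are light is at most $2^{-3m}$.
\end{proposition}

\begin{proof}
Fix an irregular type $I$, and put $Y=\cA(I)$ and $u=\dim Y$. Take $\alpha$ and $P$ from Corollary~\ref{invariant}, and put $\Delta=\dist(Y,P)$. Choose a pattern defining $P$, and let $I_0\subseteq\cA^k$ be generated by its equations. Then $Y_0:=\cA(I_0)=P\cap\cA^k$, and $Y\ne Y_0$ because $I$ is irregular. By Lemma~\ref{modules},
\begin{equation}\label{gap}
\omega r\ \le\ \dist(Y,Y_0)\ \le\ \Delta .
\end{equation}

We compare a short block with a long one. Let $P'$ be the solution space of the same pattern in $(\F_2^{\F_Q})^k$. Consider a class with subgroup $K$, and let $\bar\alpha$ be the sum of the $\alpha_i$ over this class. Its contribution to $f_\alpha(P)$ or $f_\alpha(P')$ is
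\[
\sum_O\log\frac{1+2^{-\bar\alpha|O|}}2,
\]
summed over the $K$-orbits $O$ on $G$ or on $\F_Q$, respectively. Orbits on $G$ have size $|K|$, and those on $\F_Q$ are no larger. The function $z\mapsto z^{-1}\log((1+2^{-\bar\alpha z})/2)$ is nondecreasing, by the power mean inequality. Hence $f_\alpha(P')\le f_\alpha(P)/r$. The space $\cB(I_0)$ is cut out of $P'$ by one parity check per class. So \eqref{lip}, \eqref{scaling}, and \eqref{gap} yield
\begin{equation}\label{short}
f_\alpha(\cB(I))\ \le\ f_\alpha(P')+4+\frac\Delta r\ \le\ \frac{f_\alpha(Y)+2\Delta}r+4 .
\end{equation}

Put $J=n_0/|G|=j+m/r$. Let $x$ have type $I$, and let $p$ be the probability that all the words $\Phi x^i+w^i$ are light. Apply Markov's inequality to their weights on $\Omega_0$. By the remark preceding \eqref{lip}, removing the shifts $w^i$ can only increase the exponential moment. Thus
\[
\log p\ \le\ \delta n_0\sum_i\alpha_i+jf_\alpha(Y)+mf_\alpha(\cB(I))\ \le\ -J(Ru+c\Delta)+\frac{2m\Delta}r+4m .
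\]
By \eqref{kappa}, \eqref{scaling}, and $u\le4r(Q-1)$, the logarithm of the number of tuples of type $I$ is at most
\[
\frac{\kappa u}r\ \le\ RJu\,\frac Q{Q-1}\ \le\ RJu+4Jr .
\]
Now $m\le Jr$, $m/r=o(J)$, and $r=o(\Delta)$ by \eqref{gap}. So the type $I$ contributes at most $2^{-cJ\Delta/2}$ to the expectation.

It remains to count types. A right submodule of $\cA^k$ at distance $D$ from $Y_0$ is reached from $Y_0$ by removing and adding simple modules of total dimension $D$, in at most $D/r$ steps. A step is specified by its direction, a simple module $S$, and a homomorphism, either from the current module onto $S$ or from $S$ into $\cA^k$. There are at most $|S|^k$ such homomorphisms. So there are at most $(2Q+1)^{D/r}2^{4D}\le2^{5D}$ such submodules. By \eqref{gap}, the total expectation is at most
\[
2^{O(\ell^2)}\sum_{D\ge\omega r}2^{5D-cJD/2}\ \le\ 2^{-3m},
\]
because $J\to\infty$, $\omega\to\infty$, and $Jr\ge m$.
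\end{proof}

Regular types can be handled by direct computation. For $K\le G$, put $r_K=|KU/U|$. Define $m_K=m/r_K$ if $K$ is nontrivial, and $m_K=0$ if it is trivial.

\begin{lemma}\label{subgroup}
Let $K$ be a subgroup of $G$ that does not contain $U$. Then $|K|\le Q/(s-1)$. Furthermore, let $w,w'\in\F_2^{\Omega_0}$, and let $D$ be the minimum of $\wt(w+z)+\wt(w'+z)$ over the $K$-fixed words $z\in\F_2^{\Omega_0}$. If $v$ is uniform on $W^K$, then
\[
|\Lambda^K|\cdot\Pr\bigl[\wt(v+w)\le d,\ \wt(v+w')\le d\bigr]\ \le\ 2^{\,1-cD/|K|-cm_K}.
\]
\end{lemma}

\begin{proof}
Let $K_0=K\cap U$. The $r_K$ multipliers of $K$ act freely on the nonzero translations in $K_0$. So $r_K$ divides $|K_0|-1$ as well as $Q-1$, and hence it divides the positive integer $Q/|K_0|-1$. So does $s-1$, which is coprime to $r_K$. This gives $|K|=r_K|K_0|\le Q/(s-1)$.

Each element of $G\setminus U$ has exactly one fixed point in $\F_Q$. Counting orbits by Burnside's lemma, we find $\dim\cB^K=(Q-|K_0|)/|K|$. By \eqref{kappa},
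\begin{equation}\label{fixed}
\dim\Lambda^K\ \le\ \frac{Rn_0}{|K|}-\frac{\kappa(|K_0|-1)}{|K|} .
\end{equation}

Put $\rho=\delta/(1-\delta)$. The probability in the lemma is at most
\begin{equation}\label{chernoff}
\rho^{-d/|K|}\ \E\,\rho^{(\wt(v+w)+\wt(v+w'))/(2|K|)} .
\end{equation}
The random variable here is a product over the $K$-orbits $O\subseteq\Omega_0$. Put $o=|O|/|K|\le1$. Depending on the constant value of $v$ on $O$, the factor of $O$ is $\rho^\tau$ or $\rho^{o-\tau}$, for some $\tau=\tau_O\in[0,o/2]$. We have $\sum_O\tau_O=D/(2|K|)$.

The values of $v$ on the $K$-orbits are uniform, subject to one condition for each $KU$-orbit: the values on the $K$-orbits inside it sum to zero. (Each of these $K$-orbits meets each $U$-orbit inside the $KU$-orbit in an odd number of points.) For positive functions $g_i$ and uniform bits $z_i$ with sum zero,
\[
\E\prod_ig_i(z_i)=\prod_i\frac{g_i(0)+g_i(1)}2+\prod_i\frac{g_i(0)-g_i(1)}2 .
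\]
Each condition involves at least $Q/|K|\ge s-1$ orbits, and for our factors $|g_i(0)-g_i(1)|\le(1-2\delta)(g_i(0)+g_i(1))$. So the conditions increase the expectation by a factor of at most $(1+(1-2\delta)^{s-1})^n\le2$, compared with independent values.

Let $\varphi(x)=\ln\cosh\bigl(\frac x2\ln\rho\bigr)$, and put $p=\varphi(1)$ and $p'=3\varphi(1/3)$. The function $\varphi$ is strictly convex, with $\varphi(0)=0$. So $p'$ and $p-p'$ are bounded below by positive constants, $\varphi(x)\le px$ on $[0,1]$, and $\varphi(x)\le p'x$ on $[0,1/3]$. It follows that
\[
\frac{\rho^\tau+\rho^{o-\tau}}2=\rho^{o/2}\exp\varphi(o-2\tau)
\le\Bigl(\frac{1+\rho}2\Bigr)^{o}\exp\bigl(-2p'\tau-(p-p')\,o\,\mathbf 1_{o\le1/3}\bigr).
\]
Since $\rho^{-\delta}(1+\rho)/2=2^{-R}$, the expression \eqref{chernoff} is at most
\[
2^{\,1-Rn_0/|K|-cD/|K|-c\Sigma},
\]
where $\Sigma$ is the sum of $o$ over the orbits with $o\le1/3$.

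Multiply this by the bound on $|\Lambda^K|$ from \eqref{fixed}. For trivial $K$ we are done. If $K$ is nontrivial and $r_K=1$, the subtracted term in \eqref{fixed} is at least $\kappa/2\ge m$. If $r_K>1$, take an element of $K$ whose multiplier has order $r_K$. Its fixed point in $\F_Q$ has a $K$-orbit with $o=1/r_K\le1/3$. Each short block contains such an orbit, so $\Sigma\ge m/r_K$.
\end{proof}

In particular, each class of a regular type contributes a factor of at most $2$ to an expected count of light tuples. Together with Proposition~\ref{irregular}, this shows that for $k\le4$ and any fixed shifts $w^i$,
\begin{equation}\label{crude}
\sum_{x\in(\Lambda\setminus0)^k}\Pr\bigl[\text{all }\Phi x^i+w^i\text{ are light}\bigr]\ \le\ 2^{O(\ell^2)} .
\end{equation}

For $a\in\cL$ and $t\in T$, consider the pairs $(x,y)\in\Lambda\times C_1$ such that $x$ is nonzero and regular and $\Phi x+y+a+t$ is light. This set of pairs is $G$-invariant, because $G$ fixes $a$ and $t$. Let $X_a(t)$ be the number of its $G$-orbits. Thus
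\begin{equation}\label{Xdef}
X_a(t)=\sum_{x\ne0\text{ regular}}\ \sum_{y\in C_1}\frac{\mathbf 1[\Phi x+y+a+t\text{ is light}]}{|G\cdot(x,y)|} .
\end{equation}
The next two propositions show that these functions are thin with high probability.

\begin{proposition}\label{mean}
There is a constant $c_1=c_1(\varepsilon)$ such that $\E X_a(t)\le\sigma:=c_1/|G|$ for all $a\in\cL$ and $t\in T$.
\end{proposition}

\begin{proof}
We split \eqref{Xdef} according to the subgroup $K$ in the pattern of $x$.

Suppose $K$ is nontrivial. Apply Lemma~\ref{subgroup} with $w=w'=(y+a+t)|_{\Omega_0}$. A transitive $M$-set has at most $r/r_K$ orbits under $K$, so at most $2^{u_0r/r_K}$ words $y\in C_1$ are $K$-fixed. Since $u_0r=o(m)$, they contribute at most $2^{1-cm/(2r)}$. If instead $gy\ne y$ for some $g\in K$, then $\wt(gw+w)\ge d$ by Lemma~\ref{padding}(c). Hence $D\ge d$ and $D/|K|\ge d/Q\ge\varepsilon jr$. These $y$ contribute at most $|C_1|2^{1-c\varepsilon jr}\le2^{-m}$. By \eqref{sizes}, the sum over all nontrivial $K$ is $o(1/|G|)$.

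Now suppose $K$ is trivial. Then $x$ has type $0$, its orbit has size $|G|$, and $\Phi x$ is uniform on $W$. On $\Omega_0$, the word $\Phi x+y+a+t$ is uniform subject to a prescribed parity on each $U$-orbit. The generating function of its weight there is a product of $n_0/Q$ factors $2^{-Q}\bigl((1+z)^Q\pm(1-z)^Q\bigr)$. Put $\rho_1=(d-1)/(n-d+1)$. For $z=\rho_1\exp(\mathrm i\vartheta)$ with $|\vartheta|\le\pi/2$, and for small enough $c$,
\[
|1+z|\le(1+\rho_1)\exp(-c\vartheta^2),\qquad
|1-z|\le\sqrt{1+\rho_1^2}\le(1+\rho_1)\exp(-c-c\vartheta^2).
\]
So the product has modulus at most $2((1+\rho_1)/2)^{n_0}\exp(-cn_0\vartheta^2)$. The same bound holds at $-z$. By Cauchy's formula, the probability of weight exactly $q$ on $\Omega_0$ is $O\bigl(n^{-1/2}\rho_1^{-q}((1+\rho_1)/2)^{n_0}\bigr)$.

Sum this over $q\le d-1-\wt(y|_{\Omega_1})$, and average over $y\in C_1$. By Lemma~\ref{padding}(a), $y|_{\Omega_1}$ is uniform. The average probability of being light is therefore
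\[
O\Bigl(n^{-1/2}\rho_1^{-(d-1)}\Bigl(\frac{1+\rho_1}2\Bigr)^{n}\Bigr)
=O\bigl(n^{-1/2}2^{nh((d-1)/n)-n}\bigr)=O\bigl(1/\fGV\bigr),
\]
by \eqref{volume}. There are at most $2^{k_0}\le\fGV$ pairs $(x,y)$, each weighted by $1/|G|$.
\end{proof}

\begin{proposition}\label{fourier}
Let $f_a(t)=X_a(t)-\E X_a(t)$. With probability $1-o(1)$, we have $|\widehat{f_a}(\xi)|\le2^{-m/5}$ for all $a\in\cL$ and all $\xi$.
\end{proposition}

\begin{proof}
Fix $a$. Since $|\cL|\le2n^2$, by Markov's inequality it suffices to prove that
\begin{equation}\label{fourth}
\E\sum_\xi\widehat{f_a}(\xi)^4\ =\ \mathop{\E}_{t_1+t_2+t_3+t_4=0}\ \E_\Phi\prod_{i=1}^4f_a(t_i)\ \le\ 2^{-0.9m+o(m)} .
\end{equation}
Expand each factor using \eqref{Xdef}. The orbit weights are at most $1$, and there are $2^{o(m)}$ choices of $y^1,\dots,y^4$. So we fix these words and put $w^i=y^i+a+t_i$. Let $\chi_i$ be the indicator that $\Phi x^i+w^i$ is light, and let $p_i=\E\chi_i$. We must bound the sum of $\bigl|\E\prod_i(\chi_i-p_i)\bigr|$ over all $x^1,\dots,x^4$ that are individually nonzero and regular, on average over the $t_i$.

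If some $\cA x^i$ meets $\sum_{i'\ne i}\cA x^{i'}$ only in $0$, then $\Phi x^i$ is independent of the other three images, and the term vanishes. Call the remaining quadruples \emph{linked}. For these we use
\begin{equation}\label{expand}
\Bigl|\E\prod_i(\chi_i-p_i)\Bigr|\ \le\ \sum_{H\subseteq\{1,2,3,4\}}\E\Bigl[\prod_{i\in H}\chi_i\Bigr]\prod_{i\notin H}p_i .
\end{equation}

\emph{Terms with $H\ne\{1,2,3,4\}$.} Pick $i\notin H$, fix the other three messages, and let $\cN$ be the module they generate. We claim that, for every $K$, at most a fraction $2^{-m}$ of the $x\in\Lambda^K$ satisfy $\cA x\cap\cN\ne0$.

To see this, fix $x$ and apply to it a uniformly random module automorphism $\pi$ of $\Lambda$; note that $\pi$ preserves $\Lambda^K$. For a simple module $S$,
\[
|\Hom_G(S,\cA x)|\le|S|,\qquad|\Hom_G(S,\cN)|\le|S|^3,\qquad|\Hom_G(S,\Lambda)|=|S|^{\kappa/r} .
\]
By semisimplicity, $\pi$ sends a given embedding of $S$ in $\Lambda$ to a uniformly random one. Hence
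\[
\Pr[\pi(\cA x)\cap\cN\ne0]\ \le\ \sum_S\frac{|S|^4}{|S|^{\kappa/r}-1}\ \le\ 2Q\,2^{4r-\kappa}\ \le\ 2^{-m},
\]
where we used $|S|\ge2^r$ and \eqref{kappa}. Averaging over $x\in\Lambda^K$ proves the claim.

If the pattern of $x^i$ has subgroup $K$, then $p_i\le2/|\Lambda^K|$ by Lemma~\ref{subgroup}. So the sum of $p_i$ over those $x^i$ that make the quadruple linked is at most $2^{O(\ell^2)-m}$. The sum of the remaining factors over the other three messages is at most $2^{O(\ell^2)}$, by \eqref{crude}. These terms therefore total at most $2^{-m+o(m)}$.

\emph{Terms with $H=\{1,2,3,4\}$.} Irregular quadruples contribute at most $2^{-3m}$, by Proposition~\ref{irregular}. Consider a regular type of linked quadruples. Its pattern has a class with at least two members, since otherwise the sum of the modules $\cA x^i$ would be direct. Let $i$ be the leader of this class, $K$ its subgroup, and $x^{i'}=gx^i$ another member. Apply Lemma~\ref{subgroup} to the restrictions of $w^i$ and $g^{-1}w^{i'}$ to $\Omega_0$. On the short blocks, these words equal $t_i$ and $t_{i'}$. If they differ on $q$ short blocks, then $D\ge Qq$, and so
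\[
cD/|K|\ \ge\ c(s-1)q\ \ge\ 10q .
\]
Every other class contributes a factor of at most $2$, so the type contributes at most $16\cdot2^{-10q}$. In \eqref{fourth}, the sum $t_i+t_{i'}$ is uniform on $T$. The average of $2^{-10q}$ is thus $((1+2^{-10})/2)^m\le2^{-0.9m}$. Summing over the $2^{O(\ell^2)}$ patterns proves \eqref{fourth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cosets}]
Each of the following events has probability $1-o(1)$.
\begin{itemize}
\item[(i)] No word $\Phi x+y+a+t$ is light, where $x\in\Lambda$ is irregular, $y\in C_1$, $a\in\cL$, and $t\in T$. This follows from Proposition~\ref{irregular}, since there are $2^{m+o(m)}$ triples $(y,a,t)$.
\item[(ii)] $X_0(0)=0$. This follows from Proposition~\ref{mean}.
\item[(iii)] Every $X_a$ is $\sigma$-thin. This follows from Propositions~\ref{mean} and~\ref{fourier}.
\end{itemize}
Fix a $\Phi$ for which all three hold. By (i), (ii), and Lemma~\ref{padding}(c), the word $\Phi x+y$ is not light for any $(x,y)\ne(0,0)$. So $C$ has dimension $k_0$ and minimum distance at least $d$. In the same way, if $a\ne0$ and $X_a(t)=0$, then the coset $a+t+C$ contains no light word.

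Let $N=\lceil2n^{3/2}\ell^{-16}\rceil$. By \eqref{sizes}, we have $N\le m|G|/(40c_1)=m/(40\sigma)$ and $N<\sigma^22^{m/5}$. Since $|\cL|\ge n^2$, we may choose distinct $a_1,\dots,a_N\in\cL$. Proposition~\ref{greedy} gives $t_1,\dots,t_N\in T$ with $X_{a_i+a_{i'}}(t_i+t_{i'})=0$ for all $i<i'$. The cosets $a_i+t_i+C$ are then at mutual distance at least $d$. In particular they are distinct, and their union is the required code.
\end{proof}

\section{An Application and Open Problems}\label{sec:open}

Let $\chi_{d-1}(n)$ be the least number of codes of minimum distance at least $d$ into which $\F_2^n$ can be partitioned. At fixed relative distance, Jiang and Vardy~\cite[Section~V]{JV} obtained $\chi_{d-1}(n)=O(V(n,d-1)/n)$. The coset structure in Theorem~\ref{cosets} improves this as well.

\begin{corollary}
If $\varepsilon\le d/n\le1/2-\varepsilon$, then $\chi_{d-1}(n)=O\bigl(V(n,d-1)(\log n)^{17}/n^{3/2}\bigr)$.
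\end{corollary}

\begin{proof}
The group $\F_2^n/C$ has order $q\le2V(n,d-1)$, and the code of Theorem~\ref{cosets} is an $N$-element subset of it. Taking $\lceil(q/N)\ln N\rceil$ random translates of this subset leaves at most $q/N$ elements uncovered on average. Cover each of these by one more translate. Then $\F_2^n$ is covered by $O((q/N)\log N)$ codes of distance at least $d$, and any such cover can be trimmed to a partition.
\end{proof}

Three questions remain. First, can linear codes achieve a superlinear gain? The $N$ cosets chosen in Proposition~\ref{greedy} need not form a subgroup, so our proof does not improve the bounds of~\cite{YZ2,Saglam} within the class of linear codes. Second, does \eqref{new} extend to every fixed alphabet? This would seem to require a $q$-ary form of Theorem~\ref{stability}. Third, can the exponent $3/2$ be increased? Our gain is of order $m|G|$, which is about $nr/\log n$. Here $r$ is the order of a point stabilizer, and for the groups we use, $r<\sqrt{|G|}<\sqrt n$. Klartag's quadratic improvement for lattice packings~\cite{Klartag} suggests $n^2$ as the next target.

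\end{document}
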